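\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\vfi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ubd}{\overline{\dim}_B\,}

\title{On the dimension of typical attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

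\begin{abstract}
Farmer, Ott and Yorke conjectured that the Hausdorff and box dimensions of a typical attractor coincide. We prove this for typical $C^\infty$ flows in any dimension, for every attractor whose dimension exceeds the number of singular values of the tangent flow that do not decay at a uniform exponential rate. No hyperbolicity is assumed and singularities are allowed. The common value is given by a variational formula involving entropy and Lyapunov exponents. The result covers all singular-hyperbolic attractors of a typical flow, whatever the dimension of the volume expanding central direction. We also determine when a typical partially hyperbolic attractor has less than full dimension, and hence zero volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the first questions about a chaotic attractor is how large it is. Proper hyperbolic attractors of smooth flows have zero volume by the work of Bowen and Ruelle \cite{BR}. Alves, Ara\'ujo, Pacifico and Pinheiro \cite{AAPP} proved the same for singular-hyperbolic attractors of $3$-flows, such as the Lorenz attractor, and Zhang and Zang \cite{ZZ} treated sectional-hyperbolic sets in higher dimensions.

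The finer question is that of dimension. Farmer, Ott and Yorke \cite{FOY} conjectured in 1983 that the Hausdorff and box dimensions of a typical attractor are equal. The Lyapunov dimension bounds the dimension of any attractor \cite{DO,Le}, but it ignores entropy and is usually too large. Exact formulas are known for conformal hyperbolic sets \cite{MM} and, under transversality or genericity assumptions, for self-affine sets \cite{Fa88}, solenoids \cite{Bo,GPU} and surface repellers \cite{LPTX}; see \cite{FS} for the corresponding upper bound for repellers. These results rest on uniform expansion or contraction. For singular-hyperbolic attractors of $3$-flows a Bowen formula was conjectured in \cite{AGP}, and lower bounds are given in \cite{RV}.

In this paper we compute the dimension of typical attractors under a dissipation condition alone. The phase space has any dimension, and the attractor may contain singularities, homoclinic tangencies, periodic orbits of different indices and non-hyperbolic measures.

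\subsection{Entropy, dissipation and typical vector fields}

Let $M$ be a closed Riemannian $d$-manifold and let $(Y_t)$ be the flow of a $C^\infty$ vector field $Y$. A compact invariant set $\Lambda$ is \emph{isolated} if $\Lambda=\bigcap_{t\in\RR}Y_t(U)$ for some compact neighborhood $U$ of $\Lambda$. Its \emph{unstable set} is then
\[
Z=\bigcap_{t\ge0}Y_t(U).
\]
If $Y_t(U)\subset U$ for $t\ge0$, then $\Lambda$ is an \emph{attracting set} and $Z=\Lambda$. Transitivity will play no role.

Let $\mu$ be an ergodic probability with entropy $h_\mu$ and Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Write $\lambda^-=\min\{\lambda,0\}$. For $s\in[0,d]$ with integer part $j$ put
\[
P_\mu(s)=h_\mu+\lambda_1^-+\dots+\lambda_j^-+(s-j)\lambda_{j+1}^-,
\]
the last term being absent if $s=d$. Define
\[
D(\mu)=\max\{s: P_\mu(s)\ge0\},\qquad
D(\Lambda)=\sup\{D(\mu):\mu\text{ ergodic on }\Lambda\}.
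\]
By Ruelle's inequality $D(\mu)$ is at most the Lyapunov (Kaplan--Yorke) dimension of $\mu$. The two are equal when $\mu$ satisfies Pesin's entropy formula.

We write $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ for the singular values of a linear map $A$, with $\sigma_{d+1}=0$.

\begin{definition}\label{d:k}
The \emph{dissipation index} $k(Z)$ is the least integer $k\ge0$ for which there are $C,c>0$ such that
\[
\sigma_{k+1}\big(DY_t(Y_{-t}x)\big)\le Ce^{-ct}\quad\text{for all }x\in Z\text{ and }t\ge0.
\]
\end{definition}

For instance, $k(Z)\le k$ if $(k+1)$-dimensional volumes are uniformly contracted. An attracting set $\Lambda$ is \emph{partially hyperbolic} if it has a dominated splitting $T_\Lambda M=E\oplus F$ with $E\ne0$ uniformly contracted. In this case $k(\Lambda)\le\dim F$. As in \cite{AAPP}, we call it \emph{singular-hyperbolic} if moreover its singularities are hyperbolic and $|\det DY_t|_F|$ grows at a uniform exponential rate.

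\begin{definition}
A property holds for \emph{typical} vector fields if there is a compactly supported probability $\PP$ on the space of $C^\infty$ vector fields such that, for \emph{every} $C^\infty$ field $X$, the field $X+V$ has the property for $\PP$-almost every $V$.
\end{definition}

This is the idea of prevalence \cite{HSY}. One explicit measure $\PP$ serves for all our results. Its support can be taken as close to $0$ as we wish, so the fields we obtain are $C^\infty$ dense.

\subsection{Statement of the results}

The main result is the following.

\begin{maintheorem}\label{mthm:formula}
Let $\Lambda$ be any attracting set of a typical vector field. If $\ubd\Lambda>k(\Lambda)$, or if $D(\Lambda)>k(\Lambda)$, then the box dimension of $\Lambda$ exists and
\[
\dim_H\Lambda=\dim_B\Lambda=D(\Lambda).
\]
\end{maintheorem}

It comes from two unconditional inequalities, which apply to sets of saddle type as well.

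\begin{maintheorem}\label{mthm:bounds}
Let $\Lambda$ be any isolated set of a typical vector field, with unstable set $Z$. Then
\begin{enumerate}
\item $\ubd Z\le\max\{D(\Lambda),k(Z)\}$;
\item $\dim_HZ\ge D(\mu)$ for every ergodic $\mu$ on $\Lambda$ with $h_\mu>0$.
\end{enumerate}
\end{maintheorem}

For singular-hyperbolic sets the hypothesis of Theorem~\ref{mthm:formula} is automatic.

\begin{maintheorem}\label{mthm:singular}
Every singular-hyperbolic attracting set $\Lambda$ of a typical vector field satisfies
\[
\dim F<\dim_H\Lambda=\dim_B\Lambda=D(\Lambda).
\]
\end{maintheorem}

This includes the multidimensional Lorenz attractors of \cite{BPV} and the wild attractors of \cite{TS}. For $d=3$ it gives the formula conjectured in \cite{AGP}, for typical fields. The next case needs no splitting.

\begin{maincorollary}\label{mcor:three}
Let $\Lambda$ be an attracting set of a typical vector field. If $\Lambda$ has positive topological entropy and the flow uniformly contracts $3$-dimensional volumes over $\Lambda$, then $\dim_H\Lambda=\dim_B\Lambda=D(\Lambda)>2$.
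\end{maincorollary}

Concerning volume we obtain an exact alternative. Note that $P_\mu(d)\le0$ is Ruelle's inequality for the reversed flow.

\begin{maincorollary}\label{mcor:volume}
Let $\Lambda$ be a partially hyperbolic attracting set of a typical vector field. If $\sup_\mu P_\mu(d)<0$, then $\ubd\Lambda<d$, and so $\Lambda$ has zero volume. Otherwise $\dim_H\Lambda=d$.
\end{maincorollary}

These results do not settle the conjecture of \cite{FOY} for attractors of dimension at most $k(\Lambda)$. Nor do they decide the volume in the second case of Corollary~\ref{mcor:volume}. The restriction to typical fields is necessary, as we show in Section~\ref{sec:singular}.

Both inequalities of Theorem~\ref{mthm:bounds} follow from one counting estimate. An orbit segment which passes only once through a small ball can be displaced by a perturbation in that ball. Using high moments, we deduce that no smooth disk meets many more backward itineraries than a random one would. Since this holds for \emph{all} disks, it can be iterated with no further randomness. Segments with too many close returns escape the argument. However, apart from few itineraries, they are rare for every invariant measure, and hence rare along every long orbit.

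Random translations were used to compute dimension in \cite{Fa88,JPS}, and estimates on many branches at once appear in \cite{Fa10,Ts}. For conformal iterated function systems, a single null set of parameters serving all ergodic measures was found in \cite{BSS}. Our geometric tools are due to Yomdin.

Section~\ref{sec:setting} fixes the tools and the constants, and Section~\ref{sec:count} proves the counting estimate. Section~\ref{sec:measures} collects facts on invariant measures. The two parts of Theorem~\ref{mthm:bounds} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and the remaining statements in Section~\ref{sec:singular}.

\section{Perturbations, charts and words}\label{sec:setting}

\subsection{The random vector field}

For each large integer $n$ put
\[
\delta_n=\exp(-n^{1/2}),\qquad \alpha_n=\exp(-n^{3/4}),
\]
and choose a maximal $\delta_n$-separated set $\mathcal C_n\subset M$. For $c\in\mathcal C_n$ let $\chi_c:M\to[0,1]$ be equal to $1$ on $B(c,2\delta_n)$ and supported in $B(c,3\delta_n)$, with $C^r$ norm $O_r(\delta_n^{-r})$ for every $r$. Let $v_c$ be uniformly distributed in $[-1,1]^d$, independently for all pairs $(n,c)$. We view $v_c$ as a constant vector field in normal coordinates at $c$. Then $\PP$ is the law of
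\[
V=\sum_n\alpha_n\sum_{c\in\mathcal C_n}\chi_cv_c .
\]
The supports at each level $n$ have bounded overlap, so the series converges in every $C^r$ norm, uniformly in the variables. Omitting the first levels makes $V$ as small as we like.

Fix $X$. The fields $Y=X+V$ form a compact family in the $C^\infty$ topology. Our statements are unchanged when this family is multiplied by a small constant, which we absorb in $X$ and $\alpha_n$. So we assume that
\[
|Y|\le1,\qquad\|DY_t\|\le e^{|t|},
\]
and that for $|t|\le2$ the map $DY_t$ is within $1/2$ of the identity in normal coordinates centered near the orbit. Second derivatives of $Y_t$ are $O(e^{2|t|})$. We mostly follow orbits backwards, and we write
\[
x(t)=Y_{-t}(x).
\]

\subsection{Two theorems of Yomdin}

Embed $M$ isometrically in a Euclidean space. Let $Q=[0,1]^d$ and $\|\gamma\|_r=\max_{1\le i\le r}\sup\|D^i\gamma\|$. A \emph{chart} is a $C^r$ map $\gamma:Q\to M$ with $\|\gamma\|_r\le1$. It may be degenerate. We fix a finite \emph{atlas} of charts which are embeddings and whose images cover $M$.

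\begin{theorem}[Reparametrization \cite{Y87,Gr}; see also \cite{Bu}]\label{t:yomdin}
Given $\eta>0$, for every large $r$ there are $\eps_0,C>0$ with the following property, for all $Y$ in our family and also for $-Y$. For any chart $\gamma$ and any curve $y:[0,\tau]\to M$, the set
\[
\{\xi\in Q:\dist(Y_t\gamma(\xi),y(t))\le\eps_0\text{ for }0\le t\le\tau\}
\]
is covered by the images of at most $Ce^{\eta\tau}$ maps $\psi:Q\to Q$ such that $\|\psi\|_r\le1$ and $Y_t\gamma\psi$ is a chart for $0\le t\le\tau$.
\end{theorem}

\begin{theorem}[Quantitative Sard theorem \cite{Y83}]\label{t:sard}
Let $G$ map $[0,1]^p$ to a Euclidean space, with $\|G\|_r\le1$. For any set $\Sigma\subset[0,1]^p$ and $0<\rho<1$, the image $G(\Sigma)$ is covered by
\[
C\rho^{-2p/r}\sup_{\Sigma}\prod_i\max\{1,\sigma_i(DG)/\rho\}
\]
balls of radius $\rho$, where $C$ depends only on $r$ and the dimensions.
\end{theorem}

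The usual statement assumes $\sigma_i(DG)\le s_i$ on $\Sigma$, and implies the bound $C\rho^{-p/r}\sum_{l\ge0}s_1\cdots s_l\rho^{-l}$. To get the form above, split $\Sigma$ according to the dyadic sizes of the numbers $\max\{\sigma_i(DG),\rho\}$.

\subsection{Words and their complexity}

Fix a rational $\eta\in(0,1)$. Take $r\ge30d^2/\eta$ and $\eps_0<1$ as in Theorem~\ref{t:yomdin}. There is a constant $A_0$, independent of $\eps<1$, which bounds the number of $\eps$-separated points in a ball of radius $5\eps$. Choose an integer $T\ge2$ with $A_0\le e^{\eta T}$, and put
\[
\T=T\mathbb Z,\qquad\eps=\eps_0e^{-2T}/20.
\]
With this choice:
\begin{enumerate}
\item[($\star$)] two orbits of the same field which are $8\eps$-close at some time stay $\eps_0/2$-close for a time $2T$ in both directions.
\end{enumerate}
Let $\A$ be a maximal $\eps$-separated subset of $M$, and put $\theta=\eta/\log\#\A$. From now on, constants $C$ and terms $o(n)$ may depend on these choices.

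Let $n\in\T$ be positive. A \emph{word of length $n$} is a sequence $w=(w_t)$ in $\A$ indexed by $\T\cap[0,n]$. We write $w_{(a,b]}$ for its restriction to $(a,b]$, which is empty if $a\ge b$.

\begin{definition}\label{d:simple}
A point $x$ \emph{follows} $w$ if $\dist(x(t),w_t)<2\eps$ for all $t\in\T\cap[0,n]$. A time $m\in\T\cap[0,n]$ is \emph{isolated} for $x$ if
\[
\dist(x(t),x(m))>20\delta_n\quad\text{for all real }t\in[0,n]\text{ with }|t-m|\ge1.
\]
The point $x$ is \emph{$n$-simple} if fewer than $\theta n$ times in $\T\cap[0,n]$ fail to be isolated.
\end{definition}

We measure complexity with a universal code. Enumerate as $p_1,p_2,\dots$ the Markov chains on $\A$ of all finite orders with positive rational transition probabilities and uniform initial distribution. For a finite string $u$ put $K(u)=-\log\sum_i2^{-i}p_i[u]$. For every $l\ge0$,
\begin{equation}\label{e:kraft}
\sum_{u\in\A^l}e^{-K(u)}=1 .
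\end{equation}
Neither the words nor $K$ depend on $V$.

\section{Counting itineraries of a typical flow}\label{sec:count}

Let $\BB$ denote the closed unit ball of $\RR^d$ or of a tangent space. Given $n$, a chart $\gamma$, a radius $\rho\ge e^{-n}$ and a point $x=\gamma(\xi)$, consider for $0\le m\le n$ the convex subsets of $T_{x(m)}M$
\[
\E_m^-=\BB\cap D(Y_{-m}\gamma)(\xi)\,\BB,\qquad
\E_m^+=\BB\cap\rho\,DY_{n-m}(x(n))\,\BB,
\]
and put $J_m(\xi)=\vol(\E_m^-+\E_m^+)$. In a linear model, $J_m$ is the chance that the two halves of the orbit still meet after a random translation at time $m$. Observe that
\begin{equation}\label{e:floor}
\E_m^+\supset e^{-2n}\BB .
\end{equation}
The next theorem is the only place where randomness is used.

\begin{theorem}\label{t:count}
For almost every $V$ the following holds for all large $n\in\T$. Take any chart $\gamma$, any $y\in M$, $\rho\in[e^{-n},1]$, $R\ge1$ and $n_1\in\T\cap[0,n]$, and prescribe the letters at the times in $(n_1,n]$. Among the words $w$ of length $n$ with these letters, at most $e^{12\eta n}R$ are followed by an $n$-simple point $x=\gamma(\xi)$ such that $x(n)\in B(y,\rho)$ and
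\begin{equation}\label{e:J}
J_m(\xi)\le R\,e^{-K(w_{(m,n_1]})}\quad\text{for all }m\in\T\cap[0,n].
\end{equation}
\end{theorem}

We first fix the \emph{data} $\gamma,y,\rho,R,n_1$ and the prescribed letters, allowing $\rho\le6$. Call $x=\gamma(\xi)$ a \emph{witness} for a word $w$ with these letters if it satisfies the conditions of the theorem, with $2\eps$ and $20\delta_n$ relaxed to $3\eps$ and $10\delta_n$ in Definition~\ref{d:simple}. Let $E(w)$ be the event that $w$ has a witness. For $c\in\mathcal C_n$, let $E(w,m,c)$ be the event that $w$ has a witness for which $m$ is isolated, in the relaxed sense, and $x(m)\in B(c,\delta_n)$. These events are projections of Borel sets, so they are measurable for the completion of $\PP$. All estimates below are uniform in the data.

\subsection{Displacing one orbit}

\begin{lemma}\label{l:cut}
Let $n$ be large and $T\le m\le n-T$. Conditionally on all variables other than $v_c$, the event $E(w,m,c)$ has probability at most $e^{3\eta n}b$, where $b=Re^{-K(w_{(m,n_1]})}$.
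\end{lemma}

\begin{proof}
By \eqref{e:floor} the event is empty unless $b\ge e^{-3dn}$. Write $v=v_c$, and let $Y^v$ be the corresponding field.

Let $x=\gamma(\xi)$ be a witness as in $E(w,m,c)$ for some $v$. Since $m$ is isolated, the arcs $x([0,m-1])$ and $x([m+1,n])$ miss the support of $\chi_c$. Hence they are orbits of $Y^0$. By ($\star$), all arcs of the first kind stay $\eps_0$-close to one of them, whatever $v$ and $\xi$ are. The same holds for the second kind.

Cover $B(y,\rho)$ by boundedly many charts $\gamma'$ with $\|D\gamma'\|\le\rho$. Apply Theorem~\ref{t:yomdin} to $-Y^0$ and $\gamma$, and to $Y^0$ and each $\gamma'$. This gives at most $Ce^{\eta n}$ pairs of charts
\[
\gamma^-=Y^0_{1-m}\gamma\psi,\qquad\gamma^+=Y^0_{n-m-1}\gamma'\psi',
\]
which do not depend on $v$. Each witness yields, for one of these pairs, a solution $\zeta=(\zeta^-,\zeta^+)\in Q^2$ of
\[
\Phi(\zeta,v):=Y^v_{-2}(\gamma^-(\zeta^-))-\gamma^+(\zeta^+)=0
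\]
with $\psi(\zeta^-)=\xi$. Here we use normal coordinates at $c$.

At such a solution $D_\zeta\Phi$ sends the unit ball into $C\cdot DY^v_{-1}(\E_m^-+\E_m^+)$. Therefore the product of its $d$ singular values is at most $Cb$. Moreover
\[
D_v\Phi=-\alpha_n\int_{m-1}^{m+1}\chi_c(x(t))\,DY^v_{t-m-1}(x(t))\,dt .
\]
The matrices under the integral are within $1/2$ of the identity, and $\chi_c(x(t))=1$ for $|t-m|\le\delta_n$. So $\|(D_v\Phi)^{-1}\|\le\beta^{-1}$, where $\beta=\alpha_n\delta_n=e^{-o(n)}$.

The $C^r$ norm of $\Phi$ is uniformly bounded, also for $v\in[-2,2]^d$. Divide the $(\zeta,v)$ domain into $e^{o(n)}$ cubes of side about $\beta^3$. In a cube containing one of our solutions, the implicit function theorem puts all solutions on a graph $v=G(\zeta)$, defined over the whole $\zeta$-cube, with $\|G\|_r\le\beta^{-C}$. At our solutions $DG=-(D_v\Phi)^{-1}D_\zeta\Phi$, so the product of the singular values of $DG$ is at most $C\beta^{-d}b$.

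Rescale $G$ to have norm at most $1$ on the unit cube, at a cost $e^{o(n)}$, and apply Theorem~\ref{t:sard} with $p=2d$ and radius $e^{-3dn}\le b$. The values of $v$ in question have measure at most $e^{o(n)}e^{12d^2n/r}b$. Summing over the cubes and the pairs of charts proves the lemma.
\end{proof}

\subsection{High moments}

Let $N$ be the number of words which have a witness.

\begin{lemma}\label{l:moment}
For each integer $q\ge1$ and all large $n$, we have $\mathbb E(N^q)\le(e^{9\eta n}R)^q$.
\end{lemma}

\begin{proof}
Condition on the variables of all levels other than $n$. Let $\bar Y$ be the field obtained by setting those of level $n$ equal to zero. Fix words $w^1,\dots,w^p$ with $0\le p<q$, and put $H=\bigcap_iE(w^i)$. By induction on $p$, it is enough to prove
\begin{equation}\label{e:step}
\sum_w\PP(H\cap E(w))\le e^{9\eta n}R\,\PP(H).
\end{equation}

Let $\ell$ be the least element of $\T$ above $n^{1/3}$. A \emph{window} is an interval $I\subset[0,n]$ of length $\ell$ with endpoints in $\T$. It is \emph{copied} in $w$ if there are an index $i$, a real $\tau$ with $I+\tau\subset[0,n]$, and a backward orbit $z(t)$ of $\bar Y$ such that
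\begin{align*}
\dist(z(t),w_t)&<4\eps\quad\text{for }t\in\T\cap I,\\
\dist(z(t-\tau),w^i_t)&<4\eps\quad\text{for }t\in\T\cap(I+\tau).
\end{align*}
A time in $\T\cap[0,n]$ is \emph{new} for $w$ if it lies in no copied window. Let $\mathcal W_m$ be the set of words with at most $\theta n+2\ell+1$ new times in $[0,m]$.

\smallskip\noindent
\emph{Claim 1. The words of $\mathcal W_m$ have at most $e^{5\eta n+o(n)}$ restrictions to $[0,m]$.}

Fix $I$, $i$, and the value of $\tau$ up to an error $\eps_0/4$. By ($\star$), all the orbits $z$ above stay $\eps_0$-close to one of them during $I$. Theorem~\ref{t:yomdin} and a bounded subdivision sort these orbits into $Ce^{\eta\ell}$ groups, each of diameter less than $\eps$ throughout $I$. A group is compatible with at most $A_0^{\ell/T+1}$ strings on $I$. So there are at most $Ce^{2\eta\ell}$ possibilities for $w|_I$.

The union of the copied windows of $w$ is covered by at most $2n/\ell$ of them. Their triples $(I,i,\tau)$, with $\tau$ rounded, can be chosen in $e^{o(n)}$ ways. Their letters can then be chosen in $e^{4\eta n+o(n)}$ ways, and the letters at the new times in $[0,m]$ in $e^{\eta n+o(n)}$ ways. This proves the claim.

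\smallskip\noindent
\emph{Claim 2. If $m\in[\ell,n-\ell]$ is new for $w$, then}
\[
\PP(H\cap E(w,m,c))\le e^{3\eta n}R\,e^{-K(w_{(m,n_1]})}\,\PP(H).
\]

Fix all variables except $v_c$, and suppose that $E(w,m,c)$ holds for some value of $v_c$, with witness $x$. Suppose that, for some possibly different value, a witness $x'$ for some $w^i$ enters $B(c,3\delta_n)$ at a real time $m'\in[0,n]$. Then, for a time $\ell$ in both directions, the $\bar Y$-orbit through $c$ stays within $Ce^\ell(\delta_n+\alpha_n)<\eps$ of the orbits through $x(m)$ and $x'(m')$. One of $[m'-\ell,m']$ and $[m',m'+\ell]$ lies in $[0,n]$. So one of the two windows with endpoint $m$ is copied, which is a contradiction.

Thus, whatever $v_c$ is, the segments of the witnesses for the $w^i$ avoid the support of $\chi_c$. Such points remain witnesses when $v_c$ changes. Hence, for the values of the other variables that we fixed, $H$ does not depend on $v_c$. The claim now follows from Lemma~\ref{l:cut} and Fubini's theorem.

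\smallskip
Let $x$ be a witness for $w$. Consider the times in $[\ell,n-\ell]$ which are both isolated for $x$ and new for $w$. If there is none, then $w\in\mathcal W_n$. Otherwise let $m$ be the first one. Then $w\in\mathcal W_m$, and $E(w,m,c)$ holds for some $c$. We apply Claim~2, sum over the letters after time $m$ using \eqref{e:kraft}, and count the other letters using Claim~1. The left side of \eqref{e:step} is then at most
\[
e^{5\eta n+o(n)}\big(1+n\,\#\mathcal C_n\,e^{3\eta n}R\big)\PP(H).
\]
Since $\#\mathcal C_n=e^{o(n)}$, this proves \eqref{e:step}.
\end{proof}

\subsection{All charts at once}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Divide $Q$ into at most $e^{\eta n}$ cubes of side at most $e^{-10n/(r-1)}$. For each cube, classify charts by their Taylor polynomial of degree $r-1$ at its center, with coefficients rounded to precision $e^{-10n}$. Choose one chart in each class. This gives a family of $e^{Cn}$ charts such that, on each cube, any chart $\gamma$ is $Ce^{-10n}$-close in the $C^1$ norm to some member $\tilde\gamma$.

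Replacing $\gamma(\xi)$ by $\tilde\gamma(\xi)$ moves the orbit segment, and the linear maps defining $\E_m^\pm$, by at most $Ce^{-6n}$. By \eqref{e:floor} this changes each $J_m$ by a bounded factor. Replace also $y$ by the nearest point of a fixed $e^{-n}$-net, and $\rho$ by a power of two in $[3\rho,6\rho]$. A point as in the theorem then gives a witness for the new data, once $R$ is replaced by a power of two in $[CR,2CR]$.

We may assume that $R$ is less than the total number of words. So only $e^{C'n}$ sets of data need to be considered. For each of them, Lemma~\ref{l:moment} and Markov's inequality give
\[
\PP(N>e^{10\eta n}R)\le e^{-q\eta n}.
\]
Take $q>(C'+1)/\eta$ and apply the Borel--Cantelli lemma. Summing over the cubes gives the theorem.
\end{proof}

From now on $Y$ is a fixed field satisfying the conclusion of Theorem~\ref{t:count} for every rational $\eta\in(0,1)$. The rest of the argument is deterministic.

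\section{Generic orbits of invariant measures}\label{sec:measures}

In this section $\mu$ is ergodic for the map $Y_T$. We denote by $h$ and $\lambda_i$ its entropy and exponents per unit time. They are those of the flow-ergodic measure $\frac1T\int_0^T(Y_t)_*\mu\,dt$. Let $u$ be the number of positive exponents, and let $\chi\in(0,1)$ be smaller than all of them.

Let $w(x)_t$ be a point of $\A$ nearest to $x(t)$, with ties broken by a fixed order. This process has entropy at most $Th$ per letter. So its cross-entropy with respect to one of the chains $p_i$ is less than $T(h+\eta/4)$. By Birkhoff's theorem, for almost every $x$ there is $C(x)$ such that
\begin{equation}\label{e:code}
K(w(x)_{(a,b]})\le h(b-a)+\eta b/2+C(x)\qquad(0\le a\le b\text{ in }\T).
\end{equation}

We also use the standard estimates in Lyapunov charts \cite{BP}. Almost every $x$ lies in a $u$-dimensional local unstable disk $W(x)$, which is $\{x\}$ if $u=0$. After increasing $C(x)$, every $z\in W(x)$ satisfies
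\begin{gather}
\dist(z(t),x(t))\le C(x)e^{-\chi t}\qquad(t\ge0),\label{e:unstable}\\
\big|\log\sigma_i\big(DY_{b-a}(z(b))\big)-\lambda_i(b-a)\big|\le\frac{\eta b}{4d}+C(x)\qquad(0\le a\le b).\label{e:pesin}
\end{gather}
Moreover $\Leb_{W(x)}B(y,\rho)\le C(x)\rho^u$ for every ball.

\begin{lemma}\label{l:mass}
Assume $h>0$. There are a measurable partition $\mathcal P$, with conditional measures $\mu_x$, and sets $\Gamma$ of measure arbitrarily close to $1$, with constants $C_\Gamma$, such that the following holds. For $x\in\Gamma$, $\tau\ge0$ and any curve $y:[0,\tau]\to M$,
\begin{gather*}
\operatorname{diam}Y_{-\tau}(\mathcal P(x))\le C_\Gamma e^{-\chi\tau},\\
\mu_x\{z\in\Gamma:\dist(Y_tz,y(t))\le\eps_0\text{ for }0\le t\le\tau\}\le C_\Gamma e^{-(h-2\eta)\tau}.
\end{gather*}
\end{lemma}

\begin{proof}
Take a partition subordinate to the unstable manifolds, as in \cite{LY}. Almost every atom lies in a compact $C^\infty$ unstable disk. Let $B^u(z,j,a)$ be the set of points of the unstable manifold of $z$ which stay within leafwise distance $a$ of the orbit of $z$ during $j$ iterates of $Y_T$. Ledrappier and Young \cite[Part II, Section 7]{LY} prove that, almost everywhere,
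\[
\lim_{a\to0}\liminf_{j\to\infty}-\frac1{jT}\log\mu_zB^u(z,j,a)=h.
\]
So we can choose $\Gamma$ and $a>0$ with the following properties, with uniform constants. For $z\in\Gamma$ the diameter estimate holds, the atom of $z$ is covered by boundedly many charts contained in its leaf, and $\mu_zB^u(z,j,a)\le Ce^{-(h-\eta)jT}$ for all $j$.

Apply Theorem~\ref{t:yomdin} to those charts and subdivide. The set in the statement is then covered by $Ce^{\eta\tau}$ pieces whose leafwise diameter stays below $a$ up to time $\tau$. A piece which meets $\Gamma\cap\mathcal P(x)$ has $\mu_x$-measure at most $Ce^{-(h-\eta)\tau}$.
\end{proof}

The next lemma is a version for flows of the return time estimate of Ornstein and Weiss \cite{OW}. Let $I_l$ be the set of points $z$ such that $\dist(Y_tz,z)>30\delta_n$ whenever $n\ge l$ and $1\le|t|\le n$.

\begin{lemma}\label{l:return}
Assume $h>3\eta$. There is $l$ such that, for almost every $x$ and a suitable $C(x)$,
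\begin{equation}\label{e:return}
\#\{t\in\T\cap[0,b]:x(t)\notin I_l\}\le\theta b/4+C(x)\qquad(b\ge0).
\end{equation}
\end{lemma}

\begin{proof}
Take $\Gamma$ from Lemma~\ref{l:mass}, a point $x\in\Gamma$, a large $n$, and put $\ell=n^{1/3}$. Suppose that $z\in\Gamma\cap\mathcal P(x)$ satisfies $\dist(z(t),z)\le30\delta_n$ for some $t\in[1,n]$. Let $t'$ be the least multiple of $t$ with $t'\ge2\ell$. Then $t'\le n$ and $\dist(z(t'),z)\le120\ell e^{4\ell}\delta_n$.

For $0\le\tau\le\ell$, the point $Y_\tau z$ is therefore $\eps_0/4$-close to $z(t'-\tau)$, which is $C_\Gamma e^{-\chi\ell}$-close to $x(t'-\tau)$. Rounding $t'$, we see that the forward orbit of $z$ stays $\eps_0$-close, for a time $\ell$, to one of $Cn$ curves determined by $x$. By Lemma~\ref{l:mass}, such points $z$ have $\mu_x$-measure at most $CC_\Gamma ne^{-\eta\ell}$, which is summable in $n$.

Hence almost every point has such a return for only finitely many $n$. The same argument for $-Y$ deals with returns in forward time. Thus $\mu(I_l)\to1$, and Birkhoff's theorem gives \eqref{e:return}.
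\end{proof}

\section{The upper bound for the box dimension}\label{sec:upper}

For $s\in[0,d]$ with integer part $j$, let
\[
\vfi^s(A)=\sigma_1(A)\cdots\sigma_j(A)\,\sigma_{j+1}(A)^{s-j}
\]
be the singular value function. It is submultiplicative \cite{Fa88}. This section proves the following result.

\begin{theorem}\label{t:upper}
Let $\Lambda$ be isolated in $U$, with unstable set $Z$. Let $0\le s<d$, and assume that $P_\mu(s)\le0$ for every ergodic $\mu$ on $\Lambda$.
\begin{enumerate}
\item If $s\ge k(Z)$, then $\ubd Z\le s$.
\item If $Y_t(U)\subset U$ for $t\ge0$, then $\int_U\vfi^s(DY_t)\,d\Leb\le e^{o(t)}$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Part (1) of Theorem~\ref{mthm:bounds} follows by taking $s=\max\{D(\Lambda),k(Z)\}$, the case $s=d$ being trivial.

\subsection{Light orbit segments}

For a linear map $A$, let $\hat A$ be obtained from its singular value decomposition by replacing each $\sigma_i$ with $\min\{\sigma_i,1\}$. Then $\hat A\BB\subset\BB\cap A\BB\subset2\hat A\BB$.

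\begin{lemma}\label{l:linear}
Let $A,G,L$ be linear maps of $\RR^d$, with $G$ invertible, $\|L\|\le1$ and $AL\BB\subset\BB\cap G\BB$. Then
\[
\vfi^s(L)\,\vol\big((\BB\cap A\BB)+(\BB\cap G\BB)\big)\le C\vfi^s(\hat G).
\]
\end{lemma}

\begin{proof}
Write $\hat A=AS$, where $S$ is symmetric with eigenvalues $\min\{1,1/\sigma_i(A)\}$. As $\|L\|\le1$ and $\|AL\|\le1$, we have $L=SL'$ with $\|L'\|\le2$. Put $H=\hat G^{-1}\hat A$ and $g_i=\max\{1,\sigma_i(H)\}$. Then $\|HL'\|\le2$, so
\[
\sigma_i(L)\le\sigma_i(L')\le2/g_{d+1-i}.
\]
The volume in the statement is at most $C|\det\hat G|\,g_1\cdots g_d$. Finally $g_i\le\sigma_i(\hat G^{-1})$, because $\|\hat A\|\le1$ and $\|\hat G\|\le1$. The product is therefore at most $C|\det\hat G|\,\vfi^{d-s}(\hat G^{-1})=C\vfi^s(\hat G)$.
\end{proof}

Say that $x$ is \emph{light} for a word $w$ of length $n$ if it follows $w$ and one of the following holds:
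\begin{enumerate}
\item[(a)] $K(w_{(0,n]})<4\eta n$;
\item[(b)] $x$ is $n$-simple and, writing $G_m=DY_{n-m}(x(n))$,
\[
\vfi^s(\hat G_m)<e^{\eta n-K(w_{(m,n]})}\quad\text{for all }m\in\T\cap[0,n].
\]
\end{enumerate}
The set $O_n$ of points which are light for some word of length $n$ is open.

Let $\mu$ be ergodic for $Y_T$ and supported in $\Lambda$. Then almost every $x$ lies in $O_n$ for all large $n\in\T$. Indeed, if $h\le3\eta$, then \eqref{e:code} gives (a) for the word $w(x)$. If $h>3\eta$, then \eqref{e:return} shows that $x$ is $n$-simple, while \eqref{e:code} and \eqref{e:pesin} give
\[
K(w(x)_{(m,n]})+\log\vfi^s(\hat G_m)\le P_\mu(s)(n-m)+\tfrac34\eta n+C'(x).
\]

Let $\gamma$ be a chart. For each word $w$ of length $n$, property ($\star$) and Theorem~\ref{t:yomdin} give $Ce^{\eta n}$ maps $\psi$ which cover the parameters $\xi$ such that $\gamma(\xi)$ follows $w$, and for which $Y_{-t}\gamma\psi$ is a chart when $0\le t\le n$. Give each of them the weight
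\[
a(\psi)=\sup\{\vfi^s(D\psi(\zeta)):\gamma\psi(\zeta)\text{ is light for }w\}\in[0,1],
\]
with $\sup\emptyset=0$.

\begin{lemma}\label{l:block}
For all large $n\in\T$ and every chart $\gamma$, the sum of these weights, over all words of length $n$, is at most $e^{15\eta n}$.
\end{lemma}

\begin{proof}
By \eqref{e:kraft}, at most $Ce^{4\eta n}$ words satisfy (a). Let $w$ be another word, and suppose that one of its maps has weight greater than $a\in(0,1)$. Apply Lemma~\ref{l:linear} with $A=D(Y_{-m}\gamma)$, $G=G_m$ and $L=D\psi$. At some light point we get, with $\rho=1$,
\[
J_m\le Ca^{-1}e^{\eta n-K(w_{(m,n]})}\quad\text{for all }m.
\]
Use Theorem~\ref{t:count} with $n_1=n$ and a finite cover of $M$ by unit balls. It shows that there are at most $Ce^{13\eta n}/a$ such words.

Now sum over dyadic values of $a$. Only $O(n)$ of them matter, since there are $e^{O(n)}$ words in all. Each word has $Ce^{\eta n}$ maps, so the total is at most $Cne^{14\eta n}$.
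\end{proof}

\subsection{A tree of charts}

There is $C_1$ such that subdividing $Q$ into $C_1$ equal cubes, parametrized by affine maps $\psi$, makes every $Y_{-T}\gamma\psi$ a chart, for any chart $\gamma$. Choose $\kappa>0$ with $(4C_1)^{2\kappa}\le e^\eta$. Choose $n_0$ so that Lemma~\ref{l:block} holds for $n\ge n_0$ and $\sum_{n\ge n_0}e^{-\eta n}\le1/4$.

Consider the open sets $O=\bigcup_{n_0\le n\le n_2}O_n$. As $n_2\to\infty$, their measure increases to $1$ for each $Y_T$-invariant probability on $\Lambda$. These probabilities form a compact set, and the condition $\mu(O)>1-\kappa$ is open. So one value of $n_2$ makes it true for all of them. Taking limits of empirical measures, we conclude that
\begin{equation}\label{e:frequency}
\#\{\tau\in\T\cap[0,t]:x(\tau)\notin O\}\le2\kappa t+C\quad\text{whenever }x([0,t])\subset U.
\end{equation}

We build a tree. Each node $\nu$ has a time $t_\nu$, a weight $a_\nu$ and a map $\gamma_\nu:Q\to M$ such that $Y_{-t_\nu}\gamma_\nu$ is a chart. The roots are the charts of the atlas, with time $0$ and weight $1$. The children of $\nu$ have maps $\gamma_\nu\psi$, and are of two kinds.
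\begin{itemize}
\item \emph{Light children.} For each $n\in\T\cap[n_0,n_2]$, take the maps $\psi$ of Lemma~\ref{l:block} for the chart $Y_{-t_\nu}\gamma_\nu$. The time is $t_\nu+n$ and the weight is $a_\nu a(\psi)$.
\item \emph{Heavy children.} Take the $C_1$ affine maps above. The time is $t_\nu+T$ and the weight is $a_\nu$.
\end{itemize}
The number of children of a node is bounded. Let $b_\nu$ count the heavy steps leading to $\nu$. By Lemma~\ref{l:block}, the sum of
\[
a_\nu e^{-16\eta t_\nu}(4C_1)^{-b_\nu}
\]
over the children of a node is at most half of its value at that node. Hence its sum over the whole tree is finite.

Each point $x$ has a path in the tree, with parameters $\xi_\nu$ such that $x=\gamma_\nu(\xi_\nu)$. If $x(t_\nu)\in O$, we pass to a light child belonging to a word for which $x(t_\nu)$ is light. Otherwise we pass to a heavy child. Along this path submultiplicativity gives
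\begin{equation}\label{e:path}
\vfi^s(D\gamma_\nu(\xi_\nu))\le a_\nu .
\end{equation}
Let $\mathcal N_t$ be the set of nodes $\nu$ with $t_\nu\le t$ which lie on the path of some $x$ with $x([0,t_\nu])\subset U$. By \eqref{e:frequency} they satisfy $b_\nu\le2\kappa t+C$, and so
\begin{equation}\label{e:tree}
\sum_{\nu\in\mathcal N_t}a_\nu\le Ce^{17\eta t}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
(1) Let $j\ge k(Z)$ be the integer part of $s$, and let $c$ be as in Definition~\ref{d:k}. Take a small $\rho$ and put $t=\frac2c\log(1/\rho)$. Let $x\in Z$. Since $Y_{-t_\nu}\gamma_\nu$ is a chart, along the path of $x$ we have
\[
\sigma_{j+1}(D\gamma_\nu(\xi_\nu))\le\sigma_{j+1}\big(DY_{t_\nu}(x(t_\nu))\big)\le Ce^{-ct_\nu}.
\]
Stop at the first node $\nu$ where $\sigma_{j+1}(D\gamma_\nu(\xi_\nu))\le\rho$. For small $\rho$ it has a parent $\nu'$, which belongs to $\mathcal N_t$. Singular values do not increase along the path, so \eqref{e:path} gives
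\[
\prod_i\max\Big\{1,\frac{\sigma_i(D\gamma_\nu(\xi_\nu))}\rho\Big\}
\le\prod_{i\le j}\frac{\sigma_i(D\gamma_{\nu'}(\xi_{\nu'}))}\rho\le a_{\nu'}\rho^{-s}.
\]
The map $\gamma_\nu$ is a composition of $O(t)$ maps of norm at most $1$. Hence $\|\gamma_\nu\|_r\le Ct^r$ by the chain rule. After subdividing $Q$, Theorem~\ref{t:sard} covers the points which stop at $\nu$ by $Ct^{C}\rho^{-s-\eta}a_{\nu'}$ balls of radius $\rho$.

Summing with \eqref{e:tree}, we get $\ubd Z\le s+\eta+34\eta/c$. Since $c$ does not depend on $\eta$, this proves (1).

(2) Let $y\in U$. Take the last node $\nu$ with $t_\nu\le t$ on the path of $x=Y_t(y)$. Then $\nu\in\mathcal N_t$ and $t-t_\nu\le n_2$. If $\|A\|\le1$, then $\vfi^s(G)|\det A|\le\vfi^s(GA)$. Applying this to $A=D(Y_{-t_\nu}\gamma_\nu)(\xi_\nu)$ and using \eqref{e:path}, we find
\[
\vfi^s(DY_t(y))\,|\det D(Y_{-t}\gamma_\nu)(\xi_\nu)|\le Ca_\nu .
\]
The area formula and \eqref{e:tree} bound the integral by $Ce^{17\eta t}$, and $\eta$ is arbitrarily small.
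\end{proof}

\section{The lower bound for the Hausdorff dimension}\label{sec:lower}

Here we prove part (2) of Theorem~\ref{mthm:bounds}. Let $\mu$ be ergodic on $\Lambda$ with entropy $h>0$, and put $s=D(\mu)$. Take $\eta<h/3$ and replace $\mu$ by one of its ergodic components for $Y_T$. We use the notation of Section~\ref{sec:measures}. Note that $1\le u\le s$ and $h\le d$. The symbol $O(\cdot)$ will hide only constants depending on $d$, $h$ and $\chi$, and not on $\eta$.

Fix a set $\Gamma$ of positive measure from Lemma~\ref{l:mass}. Shrink the disks $W(x)$ so that they lie in $Z$. Choose a set $G$ of positive measure on which $C(x)$ is bounded. By Birkhoff's theorem we may also require that, for all large $b$, every $x\in G$ has $x(t)\in\Gamma$ for some $t\in\T\cap[b,2b]$.

\begin{lemma}\label{l:frostman}
For all small $\rho$ and all $y\in M$,
\[
\mu\{x\in G:W(x)\cap B(y,\rho)\ne\emptyset\}\le\rho^{s-u-O(\eta)}.
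\]
\end{lemma}

The lemma implies the result. Indeed, the measure $\int_G\Leb_{W(x)}d\mu(x)$ is nonzero and carried by $Z$. It gives mass at most $C\rho^{s-O(\eta)}$ to every small ball of radius $\rho$. Hence $\dim_HZ\ge s-O(\eta)$ by the mass distribution principle, and we let $\eta\to0$.

\begin{proof}[Proof of Lemma~\ref{l:frostman}]
Put $L=\log(1/\rho)$. Let $m_0$ be the least element of $\T$ above $\eta L$, and put $\rho_1=\rho e^{m_0}$. Each $x\in G$ has $x(m_0+n')\in\Gamma$ for some
\[
n'\in\T\cap[dL/h,\,4dL/h].
\]
Fix $n'$ and a point $p\in\Gamma$. Consider the points $x$ of the set in the statement for which $x(m_0+n')\in\Gamma\cap\mathcal P(p)$. We will show that the corresponding points $x(m_0+n')$ have $\mu_p$-measure at most $\rho^{s-u-O(\eta)}$. The lemma then follows by integrating over the atoms, using the invariance of $\mu$, and summing over the $O(L)$ values of $n'$.

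\smallskip\noindent
\emph{The data.} Choose $t_0\in\T$ positive with $C_\Gamma e^{-\chi t_0}<\eps/2$, and put $n_1=n'+t_0$. Let $n$ be the least element of $\T$ above $n'+2L/\chi$. For small $\rho$ we have $m_0\le n$, $n_1\le n$, $n=O(L)$ and $e^{-n}\le\rho_1\le1$.

Given $x$ as above, pick $z\in W(x)\cap B(y,\rho)$ and put $z'=z(m_0)$. Define a word of length $n$ by
\[
w_t=w(x)_{m_0+t}\quad(t\le n_1),\qquad w_t=w(p)_{t-n'}\quad(t>n_1).
\]
Its letters after time $n_1$ do not depend on $x$. By \eqref{e:unstable}, the point $z'(t)$ is within $C\rho^{\chi\eta}$ of $x(m_0+t)$ for all $t\ge0$, and this distance is much smaller than $\delta_n$. So $z'$ follows $w$, and it is $n$-simple by \eqref{e:return}.

By \eqref{e:unstable} and Lemma~\ref{l:mass}, we have $z'(n)\in B(p(n-n'),\rho_1)$. Finally $z'$ lies in $B(y(m_0),\rho_1)$, which is covered by boundedly many charts $\gamma$ with $\|D\gamma\|\le\rho_1$.

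\smallskip\noindent
\emph{The volumes $J_m$.} We estimate them at $z'$, for such a chart and the radius $\rho_1$. By \eqref{e:pesin}, the sets $\E_m^\pm$ lie in ellipsoids whose axes are, up to factors $e^{O(\eta L)}$, at most
\begin{align*}
\E_m^+:&\quad 1\ \ (u\text{ times}),\qquad\rho_1\ \ (d-u\text{ times}),\\
\E_m^-:&\quad\rho_1\ \ (u\text{ times}),\qquad\beta_i=\min\{1,\rho_1e^{|\lambda_i|m}\}\ \ (u<i\le d).
\end{align*}
The volume of a sum of two ellipsoids is at most a constant times the largest product of $l$ axes of the first and $d-l$ axes of the second, over $0\le l\le d$. Since $\rho_1\le\beta_i\le1$, we get
\[
J_m\le e^{O(\eta L)}\prod_{i>u}\beta_i\le e^{O(\eta L)}\min\{1,\rho_1^{s-u}e^{hm}\}.
\]
For the last step, let $j$ be the integer part of $s$. We keep the factors with $i\le j$, raise the next one to the power $s-j$, discard the others, and use $P_\mu(s)\ge0$.

\smallskip\noindent
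\emph{The count.} By \eqref{e:code}, we have $K(w_{(m,n_1]})\le h(n'-m)+O(\eta L)$ for $m\le n_1$. Also $e^{hn'}\rho^{s-u}\ge1$. Thus \eqref{e:J} holds with
\[
R=e^{hn'}\rho^{s-u-O(\eta)}.
\]
By Theorem~\ref{t:count}, at most $Ce^{12\eta n}R$ words occur. By ($\star$), points $x(m_0+n')$ with the same word stay $\eps_0$-close during the forward time $n'$. So by Lemma~\ref{l:mass} each word accounts for a $\mu_p$-measure of at most $C_\Gamma e^{-(h-2\eta)n'}$. The product of these two bounds is $\rho^{s-u-O(\eta)}$, as required.
\end{proof}

\section{Singular-hyperbolic attractors and zero volume}\label{sec:singular}

\begin{proof}[Proof of Theorem~\ref{mthm:formula}]
By part (1) of Theorem~\ref{mthm:bounds}, either hypothesis gives $D(\Lambda)>k(\Lambda)$ and $\ubd\Lambda\le D(\Lambda)$. If $h_\mu=0$, then $D(\mu)$ is the number of nonnegative exponents of $\mu$, which is at most $k(\Lambda)$. So the supremum $D(\Lambda)$ may be taken over measures of positive entropy. Part (2) then gives $\dim_H\Lambda\ge D(\Lambda)$. We conclude because the Hausdorff dimension never exceeds the lower box dimension.
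\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:singular}]
Let $j=\dim F$, so that $k(\Lambda)\le j<d$. By Theorem~\ref{mthm:formula} it suffices to show that $D(\Lambda)>j$. Otherwise $P_\mu(j)\le0$ for every ergodic $\mu$ on $\Lambda$, and Theorem~\ref{t:upper} gives
\[
\int_U\vfi^j(DY_t)\,d\Leb\le e^{o(t)}.
\]
On the other hand, fix a large time $\tau$. On a small neighborhood of $\Lambda$, a thin cone field around a continuous extension of $F$ is invariant under $DY_\tau$, by domination. By continuity $DY_\tau$ at least doubles the volume of every $j$-plane in these cones. All orbits from $U$ enter this neighborhood after a bounded time and stay there. Hence $\vfi^j(DY_t)$ grows exponentially, uniformly on $U$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:three}]
Since $\sigma_3^3\le\sigma_1\sigma_2\sigma_3$, we have $k(\Lambda)\le2$. An ergodic measure $\mu$ of positive entropy has a positive exponent, a negative one, and the zero exponent of the flow direction. So $P_\mu(2)=h_\mu>0$ and $D(\Lambda)>2$. Now apply Theorem~\ref{mthm:formula}.
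\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:volume}]
We have $k(\Lambda)\le d-1$, and the exponents $\lambda_d$ of the measures on $\Lambda$ lie in a compact interval of negative numbers. For $d-1\le s\le d$,
\[
P_\mu(s)=P_\mu(d)+(d-s)|\lambda_d|.
\]
Thus $D(\Lambda)<d$ if and only if $\sup_\mu P_\mu(d)<0$. In that case we apply part (1) of Theorem~\ref{mthm:bounds}. In the other case we apply Theorem~\ref{mthm:formula}.
\end{proof}

We finish with an example showing that the formula fails for some fields. Suspend a linear Anosov map of the $2$-torus with exponents $\pm\lambda$. Take the product with a flow on the circle having a sink of exponent $-b$, where $0<b<\lambda$. The attractor over the sink is a $3$-manifold. It is singular-hyperbolic, with $F$ spanned by the directions of exponents $\lambda$, $0$ and $-b$. Its volume measure $\mu$ has entropy $\lambda$, and so
\[
D(\mu)=4-b/\lambda>3=\dim_H\Lambda .
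\]
By Theorem~\ref{mthm:singular}, the dimension becomes larger than $3$ after a typical small perturbation.

\end{document}
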